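\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{df}[thm]{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}

\title[A linear test for embeddings into $\rL_q$]{A linear test for coarse and uniform\\ embeddings into $\rL_q$}
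\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Banach space embeds coarsely or uniformly into a Hilbert space exactly when it embeds linearly into $\rL_0$. Lindenstrauss asked what happens for $\rL_q$ with $q>2$. We show that a space which embeds into $\rL_q$, or into any $q$-concave Banach lattice, satisfies a two-exponent form of the Lindenstrauss--Pe{\l}czy\'nski inequality. For coarse embeddings of growth $O(t^\beta)$ with $\beta<1/q$ this gives a complete linear characterization, and the threshold $1/q$ is optimal. For arbitrary embeddings it gives necessary conditions that go beyond cotype, such as Pisier's property $(\alpha)$. We also linearize embeddings into $K$-convex spaces along any Gaussian vector, and we answer two questions of Marrakchi and de la Salle on the isometry groups of $\rL_p$-spaces.
\end{abstract}

\maketitle

\section{Introduction and main results}

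Coarse and uniform embeddings between Banach spaces cannot be differentiated, yet they often remember a good deal of linear structure. The model case is that of a Hilbert target. Aharoni, Maurey and Mityagin \cite{AMM85} proved that a Banach space embeds uniformly into a Hilbert space if and only if it is linearly isomorphic to a subspace of an $\rL_0$-space, or equivalently of an $\rL_s$-space with $0<s<1$. Randrianarivony \cite{Ra06}, building on \cite{JR06}, obtained the same description for coarse embeddings. Both proofs average the embedding over translations and apply Bochner's theorem. This also settles the case of $\rL_q$ for $q\leq 2$, because a snowflake of that space is Hilbertian. For $q>2$ there is no Bochner theorem, and Lindenstrauss raised the following problem \cite[Problem (2)]{Li98}. Its coarse version is equally natural.

\begin{question}
Which Banach spaces embed uniformly into $\rL_q$, for a given $2<q<\infty$?
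\end{question}

The main restriction known so far is due to Mendel and Naor \cite{MN08}: such a space has cotype $r$ for every $r>q$. Further metric inequalities, valid in $\rL_q$, rule out specific bi-Lipschitz and snowflake embeddings \cite{NS16a,Na16,NS16b}. In the other direction, many spaces that do not embed linearly into $\rL_q$ do embed nonlinearly, such as $\ell_r$ for $2<r<q$ \cite{MN04} and $\ell_2(\ell_1)$ when $q\geq4$ \cite{NS16b}.

We do not answer the question in full. We answer its coarse version completely for embeddings of slow growth, and we prove a new necessary condition for all embeddings. Let us begin with the first result. The growth of a map $f$ is measured by
$$\omega_f(t)=\sup\{\|f(x)-f(y)\| \mid \|x-y\|\leq t\}.$$
Every coarse or uniform embedding of a Banach space has $\omega_f(t)=O(t)$ as $t\to\infty$.

\begin{letterthm}\label{letter slow}
Let $2\leq q<\infty$ and $0<\beta<1/q$. For a Banach space $E$, the following are equivalent:
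\begin{enumerate}[ \rm (i)]
\item $E$ has a coarse embedding $f$ into a $q$-concave Banach lattice with $\omega_f(t)=O(t^\beta)$.
\item The snowflake $(E,\|\cdot\|^\beta)$ has a bi-Lipschitz embedding into an $\rL_q$-space.
\item $E$ is linearly isomorphic to a subspace of an $\rL_s$-space for some (hence every) $0<s<1$.
\end{enumerate}
If $q>2$ and $\beta>1/q$, then $(\rm i)$ no longer implies $(\rm iii)$, even when the lattice is $\rL_q$.
\end{letterthm}

Thus $\rL_q$ receives no more Banach spaces than a Hilbert space does until the growth exponent reaches $1/q$, and it receives strictly more beyond that value. We do not know what happens at $\beta=1/q$.

Theorem \ref{letter slow} is the diagonal case of a statement which holds for every growth exponent. Recall the criterion of Lindenstrauss and Pe{\l}czy\'nski \cite{LP68}: $E$ embeds linearly into an $\rL_s$-space if and only if, whenever $\sum_j|\xi(y_j)|^s\leq\sum_i|\xi(x_i)|^s$ for all $\xi\in E^*$, we have $\sum_j\|y_j\|^s\leq C\sum_i\|x_i\|^s$. A nonlinear embedding preserves this criterion, at the price of separating the two exponents.

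\begin{letterthm}\label{letter two exponents}
Let $1\leq q<\infty$. Suppose that a Banach space $E$ embeds coarsely or uniformly into a $q$-concave Banach lattice, for instance into $\rL_q$. Then for all $r>q$ and $0<s<1$ there is a constant $C$ with the following property. If two finite families $(x_i)$ and $(y_j)$ in $E$ satisfy
\begin{equation}\label{weak}
\Big(\sum_j|\xi(y_j)|^r\Big)^{1/r}\leq\Big(\sum_i|\xi(x_i)|^s\Big)^{1/s}\quad\text{for all }\xi\in E^*,
\end{equation}
then
\begin{equation}\label{strong}
\Big(\sum_j\|y_j\|^r\Big)^{1/r}\leq C\Big(\sum_i\|x_i\|^s\Big)^{1/s}.
\end{equation}
Moreover:
\begin{enumerate}[ \rm (i)]
\item If the embedding is coarse and $\omega_f(t)=O(t^\beta)$ with $0<\beta<1$, one can take any $r>q\beta$.
\item If $E$ has type $p\in\,]1,2]$, one can take any $0<s<p$.
\end{enumerate}
\end{letterthm}

\begin{example}
A space as in Theorem \ref{letter two exponents} has Pisier's property $(\alpha)$. More generally, all $\Lambda(r)$-systems with coefficients in $E$ behave like Rademacher sums when $r>\max(q,2)$ (Corollary \ref{orthonormal}). These conditions are not detected by cotype. For instance, the Schatten class $S_p$ has finite cotype for $1\leq p<\infty$, and it fails $(\alpha)$ unless $p=2$ \cite{Pi78}.
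\end{example}

\begin{rem}
The bound on $r$ cannot be lowered when $q\beta>2$. Indeed, the $\beta$-snowflake of $\rL_{q\beta}$ embeds into $\rL_q$ \cite[Remark 5.10]{MN04}, and $\rL_{q\beta}$ fails the conclusion for $r<q\beta$. On the other hand, we prove no converse to Theorem \ref{letter two exponents} outside the range of Theorem \ref{letter slow}. This is the part of Lindenstrauss's problem that remains open.
\end{rem}

Let us explain the proof. We turn \eqref{weak} into two random vectors $X$ and $Y$, and we smooth the embedding by random translations in the directions of $X$, at all dyadic scales. On the Fourier side, \eqref{weak} says that this smoothing nearly kills the differences in the directions of $Y$. Complex interpolation carries such an estimate from Hilbert space to the target, as in the work of Lafforgue and Pisier on expanders \cite{La08,Pi10}. It only retains a small power of the gain, which is too little to sum over the scales. We recover the loss by using differences of \emph{high order}, for which the gain is much larger. We then return to first differences by Marchaud's argument from approximation theory \cite[Chapter 2]{DL93}. The same proof works for $\theta$-Hilbertian targets, including noncommutative $\rL_q$-spaces, when the embedding has growth exponent less than $1$ (Theorem \ref{domination}).

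When the smoothing is Gaussian, one can differentiate it. This gives actual linear maps, for every $K$-convex target.

\begin{letterthm}\label{letter Gaussian}
Suppose that a Banach space $E$ embeds coarsely or uniformly into a $K$-convex Banach space $Z$. Then there is a constant $C$ with the following property. For every Gaussian sum $G=\sum_{i=1}^n\gamma_ix_i$ in $E$, there are a probability space $\Omega$ and a linear map $T$ from $F=\operatorname{span}(x_1,\dots,x_n)$ to $\rL_2(\Omega,Z)$ such that
$$\|Ty\|\geq\|y\|\quad\text{for all }y\in F,\qquad \E\|TG\|^2\leq C^2\,\E\|G\|^2.$$
In particular, if $Z$ has cotype $q$, then $E$ has cotype $q$.
\end{letterthm}

The last assertion is the endpoint of \cite[Theorems 1.9 and 1.11]{MN08}, which give cotype $r$ for all $r>q$.

We end with affine isometric actions. Marrakchi and de la Salle \cite{MS23} proved that $\Isom(\rL_p)$ is isomorphic to a closed subgroup of $\Isom(\rL_q)$ when $p\leq q$. They also showed that for $p<q$, the displacement function $g\mapsto\|g(0)\|_p^p$ of an action on $\rL_p$ is realized by an action on an $\rL_q$-space whose linear part comes from a measure preserving action. They asked whether $p\leq\max(2,q)$ is the exact condition in the first statement, and whether $q=p$ is allowed in the second. The answers are yes and no, respectively.

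\begin{letterthm}\label{letter isom}
Write $\rL_p=\rL_p([0,1])$.
\begin{enumerate}[ \rm (i)]
\item For $0<p,q<\infty$, the group $\Isom(\rL_p)$ is isomorphic to a closed subgroup of $\Isom(\rL_q)$ if and only if $p\leq\max(2,q)$.
\item For $1<p<\infty$ with $p\neq2$, some $3$-generated subgroup of $\Isom(\rL_p)$ has a displacement function which is not realized by any action on an $\rL_p$-space with measure preserving linear part.
\end{enumerate}
\end{letterthm}

Both proofs are short. In $(\rm i)$, the results of \cite{MN08} could be used in place of Theorem \ref{letter Gaussian}.

\tableofcontents

\subsection*{Conventions}
Banach spaces are real unless stated otherwise. Random vectors take their values in finite-dimensional subspaces. We write $\|\zeta\|_r=(\E|\zeta|^r)^{1/r}$ for a scalar random variable $\zeta$ and $r>0$. The $\gamma_i$ are independent standard Gaussian variables. For type, cotype, convexity and concavity we refer to \cite{LT79,HNVW17}.

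\section{Embeddings and their targets}

\subsection{Separating maps}
We use only one consequence of embeddability, which covers the coarse and the uniform case together.

\begin{df}
Let $0<\beta\leq1$. We say that $Z$ \emph{$\beta$-separates} $E$ if for every $K>0$ there are a map $f:E\to Z$ and a radius $R>0$ such that
\begin{equation}\label{separating}
\omega_f(t)\leq t^\beta\ \text{ for all }t\geq1,\qquad \|f(x)-f(y)\|\geq K\ \text{ whenever }\|x-y\|=R.
\end{equation}
\end{df}

\begin{lem}\label{embeddings separate}
Let $f:E\to Z$ be a map between Banach spaces.
\begin{enumerate}[ \rm (i)]
\item If $f$ is a coarse embedding, then $Z$ $1$-separates $E$. If moreover $\omega_f(t)=O(t^\beta)$, then $Z$ $\beta$-separates $E$.
\item If $f$ is uniformly continuous and $\inf_{\|x-y\|=1}\|f(x)-f(y)\|>0$, then $Z$ $1$-separates $E$. This applies to uniform embeddings.
\end{enumerate}
\end{lem}
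\begin{proof}
Subdividing segments gives $\omega_f(\delta t)\leq2t\,\omega_f(\delta)$ for $t\geq1$ and $\delta>0$. For $(\rm i)$, multiply $f$ by a constant and take $R$ large. For $(\rm ii)$, use the map $x\mapsto f(\delta x)/(2\omega_f(\delta))$ with $R=1/\delta$ and $\delta$ small.
\end{proof}

\begin{lem}\label{continuous}
Suppose that $\omega_f(1)\leq1$ and let $F\subset E$ be finite-dimensional. There is a continuous map $g:F\to Z$ with $\|g(z)-f(z)\|\leq1$ for all $z\in F$.
\end{lem}
\begin{proof}
Take a locally finite partition of unity $(\phi_i)$ on $F$ such that $\phi_i$ is supported in the ball of radius $1$ around a point $z_i\in F$. Put $g=\sum_i\phi_if(z_i)$.
\end{proof}

\subsection{From lattices to interpolation spaces}
Let $0<\theta\leq1$. We call $Z$ \emph{$\theta$-Hilbertian} if it is isometric to a real subspace of a complex interpolation space $[Z_0,H]_\theta$, where $H$ is a Hilbert space. For $\theta=1$ this means that $Z$ is a Hilbert space. We need the following theorem of Pisier \cite[Theorem 2.3]{Pi79}: if $2<u<\infty$ and a Banach function lattice is $u/(u-1)$-convex and $u$-concave, both with constant $1$, then it is $(2/u)$-Hilbertian.

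\begin{prop}\label{square root}
Let $1<q<\infty$ and let $Z$ be a separable Banach lattice which is $q$-concave with constant $1$. There are a $(1/q)$-Hilbertian space $W$ and a map $J:Z\to W$ such that
$$\|Ju-Jv\|=\|u-v\|^{1/2}\quad\text{for all }u,v\in Z.$$
\end{prop}
\begin{proof}
The lattice $Z$ is order continuous and has a weak unit. We may therefore view it as a function lattice on a probability space $\Omega$ \cite[Theorem 1.b.14]{LT79}. Let $W$ be the lattice of measurable functions $w$ on $\Omega\times\R$ for which
$$\|w\|_W=\Big\|\int_\R|w(\cdot,t)|^2\rd t\Big\|_Z^{1/2}$$
is finite. The triangle inequality in $Z$ shows that $W$ is $2$-convex with constant $1$. By the $q$-concavity of $Z$ and Minkowski's inequality,
$$\Big(\sum_i\|w_i\|_W^{2q}\Big)^{1/q}
\leq\Big\|\Big(\sum_i\Big(\int|w_i|^2\rd t\Big)^q\Big)^{1/q}\Big\|_Z
\leq\Big\|\int\Big(\sum_i|w_i|^{2q}\Big)^{1/q}\rd t\Big\|_Z.$$
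So $W$ is $2q$-concave with constant $1$, and Pisier's theorem applies with $u=2q$. Finally, put $(Ju)(\omega,t)=1_{\{t<u(\omega)\}}-1_{\{t<0\}}$. Then $\int|Ju-Jv|^2\rd t=|u-v|$.
\end{proof}

We will also use Schoenberg's theorem \cite{Sc38,BDK66}: if $0<s\leq2$ and $0<b\leq s/2$, then $(\rL_s,\|\cdot\|_s^b)$ embeds isometrically into a Hilbert space.

\section{A Poincar\'e inequality}

In this section $F$ is a finite-dimensional normed space. We fix a basis of $F$ and denote by $\Lambda_L$ the cube $[-L,L]^{\dim F}$. We also fix a random vector $Y$ in $F$ which takes finitely many values $y$, with probabilities $p_y>0$.

\subsection{Averages and multipliers}
For a family $(h_y)$ of bounded continuous maps from $F$ to a Banach space, indexed by the values of $Y$, put
$$\av{h_Y}=\limsup_{L\to\infty}\Big(\frac1{|\Lambda_L|}\int_{\Lambda_L}\sum_yp_y\|h_y(z)\|^2\rd z\Big)^{1/2}.$$
This is a seminorm. It does not change if each $h_y$ is translated by a vector depending on $y$. It also does not change if all the $h_y$ are composed with the same dilation of $F$.

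A compactly supported real measure $\sigma$ on $F$ acts on continuous maps by $\sigma h(z)=\int h(z+u)\rd\sigma(u)$. These operators commute. We write $\|\sigma\|$ for the total variation, $\widehat\sigma(\xi)=\int e^{\ri\xi(u)}\rd\sigma(u)$ for $\xi\in F^*$, and $\Delta_yh=h(\cdot+y)-h$.

\begin{lem}\label{multiplier}
Let $(\sigma_y)$ be compactly supported real measures such that $\|\sigma_y\|\leq M$ for all $y$ and $\sum_yp_y|\widehat\sigma_y(\xi)|^2\leq\varepsilon^2$ for all $\xi\in F^*$. If $Z$ is $\theta$-Hilbertian and $h:F\to Z$ is bounded and continuous, then
$$\av{\sigma_Yh}\leq M^{1-\theta}\varepsilon^\theta\|h\|_\infty.$$
\end{lem}
\begin{proof}
For a complex Banach space $V$, consider the operator $h\mapsto(\sigma_yh)_y$ from $\rL_2(F,V)$ to $\ell_2(p,\rL_2(F,V))$. Its norm is at most $M$. When $V$ is a Hilbert space, its norm is at most $\varepsilon$ by Plancherel's theorem. Interpolation of Bochner spaces \cite[Theorem 5.1.2]{BL76} gives the bound $M^{1-\theta}\varepsilon^\theta$ for $V=[Z_0,H]_\theta$. Choose $L_0$ such that all the $\sigma_y$ are supported in $\Lambda_{L_0}$, and apply this bound to $h1_{\Lambda_{L+L_0}}$. Since $|\Lambda_{L+L_0}|/|\Lambda_L|\to1$, the lemma follows.
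\end{proof}

\subsection{The inequality}
The important feature of the next statement is that its constant does not depend on the dimension.

\begin{prop}\label{poincare}
Let $0<\beta<1$, $0<\theta\leq1$, $r>2\beta/\theta$ and $0<\kappa\leq1$. There is a constant $C_0=C_0(\beta,\theta,r,\kappa)$ with the following property. Let $X$ be a random vector in the unit ball of $F$ such that
\begin{equation}\label{quantile}
\P\big(|\xi(X)|\geq\|\xi(Y)\|_r\big)\geq\kappa\quad\text{for all }\xi\in F^*.
\end{equation}
Let $Z$ be $\theta$-Hilbertian and let $g:F\to Z$ be continuous, with $\omega_g(t)\leq t^\beta$ for all $t\geq1$. Then
$$\av{\Delta_Yg}\leq C_0.$$
\end{prop}

For the proof, fix integers $k\geq2$ and $m\geq1$ such that
$$2(k-1)\geq r\qquad\text{and}\qquad(1-\kappa/7)^m\leq2^{-r/2}.$$
Let $U$ be uniform on $[-1,1]$ and independent of $X$. For $j\geq0$, let $B_j$ be the law of the sum of $m$ independent copies of $2^jUX$. Put $Q_0=\delta_0$ and $Q_{j+1}=Q_j*B_j$. We first check that $Q_j$ suppresses differences of high order.

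\begin{lem}\label{decay}
Let $l\in\{k-1,k\}$ and $j\geq0$. For every bounded continuous map $h:F\to Z$, we have
$$\av{\Delta_Y^lQ_jh}\leq2^l\,2^{(1-j)r\theta/2}\,\|h\|_\infty.$$
\end{lem}
\begin{proof}
Fix $\xi\in F^*$ and write $N=\|\xi(Y)\|_r$. Since $|e^{\ri u}-1|\leq2\min(|u|,1)$ and $2l\geq r$, we have
\begin{equation}\label{difference symbol}
\big(\E|e^{\ri\xi(Y)}-1|^{2l}\big)^{1/2}\leq2^l\min(N,1)^{r/2}.
\end{equation}
Next, put $\operatorname{sinc}u=\sin(u)/u$. Then $\widehat B_i(\xi)=\big(\E\operatorname{sinc}(2^i\xi(X))\big)^m$. For $|u|\geq1$ we have $|\operatorname{sinc}u|\leq\sin1\leq6/7$. So \eqref{quantile} and the choice of $m$ give
$$|\widehat B_i(\xi)|\leq2^{-r/2}\quad\text{whenever }2^iN\geq1.$$
We claim that
\begin{equation}\label{product symbol}
\min(N,1)^{r/2}\,|\widehat Q_j(\xi)|\leq2^{(1-j)r/2}.
\end{equation}
This is clear if $N=0$. Otherwise, let $i_0\geq0$ be the least integer with $2^{i_0}N\geq1$. Then $\min(N,1)\leq2^{1-i_0}$ and $|\widehat Q_j(\xi)|\leq2^{-\max(j-i_0,0)r/2}$, which proves the claim.

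By \eqref{difference symbol} and \eqref{product symbol}, the measures $\sigma_y=(\delta_y-\delta_0)^{*l}*Q_j$ satisfy the assumptions of Lemma \ref{multiplier} with $M=2^l$ and $\varepsilon=2^l2^{(1-j)r/2}$.
\end{proof}

\begin{lem}\label{high differences}
There is a constant $C_1=C_1(\beta,\theta,r,\kappa)$ such that $\av{\Delta_Y^kg}\leq C_1$.
\end{lem}
\begin{proof}
For every $n\geq1$ we have
$$g=\sum_{j=0}^{n-1}Q_j(g-B_jg)+Q_ng.$$
The measure $B_j$ is supported in the ball of radius $m2^j$, so $\|g-B_jg\|_\infty\leq(m2^j)^\beta$. Lemma \ref{decay} gives
$$\av{\Delta_Y^kg}\leq2^k\,2^{r\theta/2}\,m^\beta\sum_{j\geq0}2^{-j(r\theta/2-\beta)}+\av{\Delta_Y^kQ_ng}.$$
The series converges because $r>2\beta/\theta$.

It remains to see that the last term tends to $0$. Fix a value $y$ of $Y$. The map $h=\Delta_yg$ is bounded, and $\Delta_y^kQ_ng=\Delta_y^{k-1}Q_nh$. By Lemma \ref{decay} with $l=k-1$, the upper mean of $p_y\|\Delta_y^kQ_ng\|^2$ over the cubes tends to $0$ as $n\to\infty$. There are finitely many values $y$, so we are done.
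\end{proof}

\begin{proof}[Proof of Proposition \ref{poincare}]
For $l\geq1$ and $j\geq0$, put $a_l(j)=\av{\Delta_{2^jY}^lg}$. The map $z\mapsto2^{-j\beta}g(2^jz)$ satisfies the same assumptions as $g$. Applying Lemma \ref{high differences} to it, we get
\begin{equation}\label{top order}
a_k(j)\leq C_12^{j\beta}\quad\text{for all }j\geq0.
\end{equation}
We now lower the order. Let $T$ be the translation by a vector $y$. Then $\Delta_{2y}=\Delta_y(T+1)$, and hence
$$\Delta_{2y}^l-2^l\Delta_y^l=\Delta_y^{l+1}\sum_{i=1}^l\binom li(1+T+\dots+T^{i-1}).$$
The coefficients on the right add up to $l2^{l-1}$. It follows that
$$a_l(j)\leq2^{-l}a_l(j+1)+\frac l2\,a_{l+1}(j).$$
The growth bound on $g$ gives $a_l(n)=O(2^{n\beta})$, with a constant which may depend on $Y$. As $\beta<1\leq l$, we have $2^{-ln}a_l(j+n)\to0$. Iterating the previous inequality therefore yields
$$a_l(j)\leq\frac l2\sum_{i\geq0}2^{-li}a_{l+1}(j+i).$$
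Thus a bound $a_{l+1}(j)\leq C2^{j\beta}$ for all $j$ implies
$$a_l(j)\leq\frac{lC}{2(1-2^{\beta-l})}\,2^{j\beta}\quad\text{for all }j.$$
Starting from \eqref{top order} and descending to $l=1$, we bound $a_1(0)=\av{\Delta_Yg}$ in terms of $\beta$, $k$ and $C_1$ only.
\end{proof}

\section{Linear consequences}

\subsection{Weak domination implies strong domination}

\begin{thm}\label{domination}
Suppose that $Z$ $\beta$-separates $E$ and that one of the following holds:
\begin{enumerate}[ \rm (a)]
\item $Z$ is $\theta$-Hilbertian, $\beta<1$ and $r>2\beta/\theta$.
\item $Z$ is a $q$-concave Banach lattice, $\beta\leq1$ and $r>q\beta$.
\end{enumerate}
Then for every $0<\kappa\leq1$ there is a constant $R$ with the following property. If $X$ and $Y$ are random vectors in $E$, if $Y$ takes finitely many values, and if
$$\P\big(\|X\|\leq1\ \text{ and }\ |\xi(X)|\geq\|\xi(Y)\|_r\big)\geq\kappa\quad\text{for all }\xi\in E^*,$$
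then $(\E\|Y\|^r)^{1/r}\leq R$.
\end{thm}
\begin{proof}
In case (a), let $C_0=C_0(\beta,\theta,r,\kappa)$. In case (b), we may increase $q$ slightly, so that $q>1$ and still $r>q\beta$. We may also renorm $Z$ so that its $q$-concavity constant is $1$ \cite[Proposition 1.d.8]{LT79}. We then let $C_0=C_0(\beta/2,1/q,r,\kappa)$. In both cases, choose $K>2$ with $(K-2)/3>\max(C_0,C_0^2)$, and take $f$ and $R$ as in \eqref{separating}.

Suppose that $X$ and $Y$ are as in the statement, but that $R_0=(\E\|Y\|^r)^{1/r}>R$. We first normalize them. Replacing $X$ by $X1_{\{\|X\|\leq1\}}$, we may assume that $\|X\|\leq1$. Let $Y'$ take the value $Ry/\|y\|$ with probability $p_y\|y\|^r/R_0^r$, for each nonzero value $y$ of $Y$. Then
$$\|Y'\|=R\qquad\text{and}\qquad\|\xi(Y')\|_r=\frac R{R_0}\|\xi(Y)\|_r\leq\|\xi(Y)\|_r.$$
So the pair $(X,Y')$ satisfies \eqref{quantile} on a finite-dimensional subspace $F\subset E$.

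Apply Lemma \ref{continuous} and divide the resulting map by $3$. We obtain a continuous map $g:F\to Z$ such that $\omega_g(t)\leq t^\beta$ for $t\geq1$, and
$$\|\Delta_yg(z)\|\geq(K-2)/3\quad\text{for all }z\in F\text{ and all }y\in F\text{ with }\|y\|=R.$$
In case (a), Proposition \ref{poincare} gives $(K-2)/3\leq\av{\Delta_{Y'}g}\leq C_0$, a contradiction. In case (b), the range of $g$ lies in a separable closed sublattice of $Z$. Let $J$ be the map given by Proposition \ref{square root} for that sublattice. Then $J\circ g$ is continuous, takes values in a $(1/q)$-Hilbertian space, and has growth exponent $\beta/2$. Proposition \ref{poincare} now gives $((K-2)/3)^{1/2}\leq C_0$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{letter two exponents}]
By Lemma \ref{embeddings separate}, Theorem \ref{domination} applies, with $\beta=1$ in general and with the given $\beta$ in case $(\rm i)$. Let $R$ be its constant for $\kappa=1/4$. Suppose that $E$ has type $p\in[1,2]$ with constant $\tau$, and let $0<s<p$. The value $p=1$ is always allowed.

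Assume \eqref{weak}. By homogeneity, we may suppose that all the $x_i$ are nonzero and that $\sum_i\|x_i\|^s=1$. Let $\zeta$ and $\zeta_i$ be independent standard symmetric $s$-stable variables, and put $S=\sum_i\zeta_ix_i$. For $\xi\in E^*$, the variable $\xi(S)$ has the same law as $(\sum_i|\xi(x_i)|^s)^{1/s}\zeta$.

We need a tail bound for $\|S\|$. There is a constant $c=c(s,p)$ such that
$$\P(|\zeta|>t)\leq ct^{-s}\quad\text{and}\quad\E\big(|\zeta|^p1_{\{|\zeta|\leq t\}}\big)\leq ct^{p-s}\qquad\text{for all }t>0.$$
For $M>0$, let $S'=\sum_i\zeta_i1_{\{\|\zeta_ix_i\|\leq M\}}x_i$. Then $\P(S\neq S')\leq cM^{-s}$. The terms of $S'$ are independent and symmetric, so $\E\|S'\|^p\leq\tau^pcM^{p-s}$. Hence
$$\P(\|S\|>M)\leq c(1+\tau^p)M^{-s}.$$
Fix $M$ such that the right side is at most $1/4$.

Let $a>0$ be the median of $|\zeta|$, and let $n$ be the number of vectors $y_j$. Put $X=S/M$ and $Y=(a/M)n^{1/r}y_I$, where $I$ is a uniform random index. By \eqref{weak}, we have $|\xi(X)|\geq\|\xi(Y)\|_r$ with probability at least $1/2$. Also $\|X\|\leq1$ with probability at least $3/4$. Theorem \ref{domination} gives \eqref{strong} with $C=RM/a$.
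\end{proof}

\subsection{Embeddings of slow growth}
When the two exponents can be chosen equal, we get a linear embedding. The following is the criterion of \cite{LP68}. We recall the argument because we need it for $s<1$.

\begin{lem}\label{LP criterion}
Suppose that \eqref{weak} implies \eqref{strong} in $E$, with $r=s>0$. Then $E$ is isomorphic to a subspace of an $\rL_s$-space.
\end{lem}
\begin{proof}
We may assume that $C\geq1$. Let $A\subset E\setminus\{0\}$ be finite. Let $\mathcal C\subset\R^A$ be the convex cone generated by the vectors $(|\xi(x)|^s/\|x\|^s)_{x\in A}$ for $\xi\in E^*$. We claim that its closure meets the box $[1,C^s]^A$.

If not, there is a vector $c\in\R^A$ which is nonpositive on $\mathcal C$ and positive on the box. The first condition says that the families
$$y_x=(c_x^+)^{1/s}\frac x{\|x\|}\qquad\text{and}\qquad x_x=(c_x^-)^{1/s}\frac x{\|x\|}$$
satisfy \eqref{weak}. The second gives $\sum_xc_x^+>C^s\sum_xc_x^-$, which contradicts \eqref{strong}.

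By the claim, there is a linear map $T_A:E\to\ell_s$ with $\frac12\|x\|\leq\|T_Ax\|\leq2C\|x\|$ for all $x\in A$. Take an ultrafilter on the finite sets $A$ which refines inclusion. The maps $T_A$ then define an isomorphic embedding of $E$ into an ultrapower of $\ell_s$, which is an $\rL_s$-space.
\end{proof}

\begin{cor}\label{linear embedding}
Suppose that $E$ has type $p\in[1,2]$ and has a coarse embedding $f$ into a $q$-concave Banach lattice with $\omega_f(t)=O(t^\beta)$. Then $E$ is isomorphic to a subspace of an $\rL_s$-space for every $s$ with $q\beta<s<p$.
\end{cor}
\begin{proof}
Apply Theorem \ref{letter two exponents} with $r=s$, and then Lemma \ref{LP criterion}.
\end{proof}

For the sharpness of Theorem \ref{letter slow} we use the following known example. The argument is of the kind introduced in \cite{KS85}, see also \cite{NS16b}.

\begin{prop}\label{mixed norm}
Let $1<u\leq q/2$. The $(u/q)$-snowflake of $\ell_u(\ell_1)$ embeds isometrically into $\rL_q$. However, $\ell_u(\ell_1)$ is not isomorphic to a subspace of an $\rL_s$-space for any $0<s<1$.
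\end{prop}
\begin{proof}
Since $u/q\leq1/2$, there is a map $\phi:\ell_1\to\ell_2$ with $\phi(0)=0$ and $\|\phi(x)-\phi(y)\|=\|x-y\|^{u/q}$. Applying $\phi$ to each coordinate embeds the snowflake into $\ell_q(\ell_2)$, which is isometric to a subspace of $\rL_q$.

Let $(e_{ij})$ be the basis of $\ell_u(\ell_1)$, where $j$ is the inner index. Let the $\eta_i$ take the values $0,1,-1$ with probabilities $\frac12,\frac14,\frac14$. Let $I$ and the $J_i$ be uniform in $\{1,\dots,n\}$. We take all these variables independent and put
$$X=\sum_{i=1}^n\eta_ie_{iJ_i},\qquad Y=\sum_{j=1}^n\eta_je_{Ij}.$$
Given a linear functional $\xi$, write $a_{ij}=\frac12(1-\cos\xi(e_{ij}))\in[0,1]$ and $a=\frac1n\sum_{i,j}a_{ij}$. Then
\begin{align*}
1-\E\cos\xi(Y)&=\frac1n\sum_i\Big(1-\prod_j(1-a_{ij})\Big)\leq\min(1,a),\\
1-\E\cos\xi(X)&=1-\prod_i\Big(1-\frac1n\sum_ja_{ij}\Big)\geq1-e^{-a}\geq\frac12\min(1,a).
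\end{align*}
Replace $\xi$ by $t\xi$ and integrate against $t^{-1-s}\rd t$ on $]0,\infty[$. We get $\E|\xi(Y)|^s\leq2\,\E|\xi(X)|^s$. A linear embedding into an $\rL_s$-space would therefore give $\E\|Y\|^s\leq C\,\E\|X\|^s$, with $C$ independent of $n$. This is impossible, since $\|X\|\leq n^{1/u}$ while $\|Y\|\geq n/2$ with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{letter slow}]
The implication $(\rm ii)\Rightarrow(\rm i)$ is clear. Corollary \ref{linear embedding} with $p=1$ shows that $(\rm i)$ gives an embedding into an $\rL_s$-space for some $s<1$.

Suppose now that $E$ embeds linearly into an $\rL_s$-space for one value $s<1$, and let $0<s'<1$. Choose $0<b\leq s/2$ with $qb<s'$. By Schoenberg's theorem, the $b$-snowflake of $E$ has a bi-Lipschitz embedding into a Hilbert space, and hence into an $\rL_q$-space. By Corollary \ref{linear embedding}, $E$ embeds linearly into an $\rL_{s'}$-space. So the two versions of $(\rm iii)$ are equivalent. Since $\beta<1/2$, we can take $s'\geq2\beta$, and Schoenberg's theorem then gives $(\rm ii)$.

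For the last assertion, apply Proposition \ref{mixed norm} with $1<u\leq\min(q\beta,q/2)$.
\end{proof}

\subsection{Orthonormal systems}
Let $r>2$. We say that a finite orthonormal system $(\varphi_i)$ of random variables is a \emph{$\Lambda(r)$-system with constant $\Lambda$} if $\|\sum_ia_i\varphi_i\|_r\leq\Lambda\|a\|_2$ for all scalars $(a_i)$.

\begin{cor}\label{orthonormal}
Suppose that $E$ embeds coarsely or uniformly into a $q$-concave Banach lattice, and let $r>\max(q,2)$. For every $\Lambda$ there is a constant $C$ with the following property. If $(\varphi_i)$ and $(\psi_i)$ are $\Lambda(r)$-systems with constant $\Lambda$ on a finite probability space, then
$$\Big(\E\Big\|\sum_i\varphi_ix_i\Big\|^r\Big)^{1/r}\leq C\,\E\Big\|\sum_i\psi_ix_i\Big\|\quad\text{for all }x_i\in E.$$
In particular, $E$ has property $(\alpha)$: there is a constant $C$ such that
$$\E\Big\|\sum_{i,j}\alpha_{ij}\varepsilon_i\varepsilon_j'x_{ij}\Big\|\leq C\,\E\Big\|\sum_{i,j}\varepsilon_i\varepsilon_j'x_{ij}\Big\|$$
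for all signs $\alpha_{ij}$ and all $x_{ij}\in E$, where the $\varepsilon_i$ and $\varepsilon_j'$ are independent Rademacher variables.
\end{cor}
\begin{proof}
By the Paley--Zygmund inequality, there is $\kappa=\kappa(r,\Lambda)>0$ such that $|\sum_ia_i\psi_i|\geq\frac12\|a\|_2$ with probability at least $2\kappa$. We may assume that some $x_i$ is nonzero. Put
$$M=\frac1\kappa\,\E\Big\|\sum_i\psi_ix_i\Big\|,\qquad X=\frac1M\sum_i\psi_ix_i,\qquad Y=\frac1{2\Lambda M}\sum_i\varphi_ix_i.$$
Then $\P(\|X\|>1)\leq\kappa$, and $\P(|\xi(X)|\geq\|\xi(Y)\|_r)\geq2\kappa$ for every $\xi\in E^*$. Theorem \ref{domination} gives the first assertion. For the second, note that $(\alpha_{ij}\varepsilon_i\varepsilon_j')$ is a $\Lambda(r)$-system with constant $r-1$, by Khintchine's inequality applied twice.
\end{proof}

\section{Gaussian linearization}

Recall that $Z$ is $K$-convex if and only if there is a constant $K_Z$ such that, for every $d$ and every $u\in\rL_2(\R^d,Z)$ with respect to the standard Gaussian measure,
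\begin{equation}\label{K-convex}
\E\Big\|\sum_{i=1}^d\gamma_i\,\E\big(\gamma_iu(\gamma)\big)\Big\|^2\leq K_Z^2\,\E\|u(\gamma)\|^2.
\end{equation}
See \cite[Section 7.4]{HNVW17}. The use of this projection to control a smoothed map goes back to \cite{MN08}, and Gaussian smoothing serves a related purpose in \cite{HN19}.

\begin{prop}\label{linearization}
The conclusion of Theorem \ref{letter Gaussian} holds whenever $Z$ is $K$-convex and $1$-separates $E$.
\end{prop}
\begin{proof}
Take $f$ and $R$ as in \eqref{separating}, with $\beta=1$ and $K=12$. We may assume that $\E\|G\|^2=1$. Since the $x_i$ span $F$, there is a basis $(e_i)_{i\leq d}$ of $F$ such that $G$ has the law of $\sum_i\gamma_ie_i$. Let $g:F\to Z$ be given by Lemma \ref{continuous}, so that $\|\Delta_xg\|_\infty\leq3+\|x\|$. Define
$$h(z)=\E\,g(z+G).$$
Then $\|h-g\|_\infty\leq4$, and so $\|h(z)-f(z)\|\leq5$ on $F$.

A translate of the Gaussian measure is given by the Cameron--Martin density. Differentiating this density shows that $h$ is of class $C^1$, with
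$$\partial_{e_i}h(z)=\E\big(\gamma_i(g(z+G)-g(z))\big).$$
In particular the derivative of $h$ is bounded. By \eqref{K-convex}, for every $z\in F$ we have
\begin{equation}\label{upper gradient}
\E\|\partial_Gh(z)\|^2\leq K_Z^2\,\E(3+\|G\|)^2\leq16K_Z^2.
\end{equation}
On the other hand, if $\|y\|=R$ then $\|h(z+y)-h(z)\|\geq12-10=2$. Therefore
$$\int_0^1\|\partial_yh(z+ty)\|^2\rd t\geq4\quad\text{for all }z\in F.$$
Average this inequality over $z\in\Lambda_L$. As the derivative of $h$ is bounded, for $L$ large enough we obtain
\begin{equation}\label{lower gradient}
\frac1{|\Lambda_L|}\int_{\Lambda_L}\|\partial_yh(z)\|^2\rd z\geq1\quad\text{for all }y\in F\text{ with }\|y\|=R.
\end{equation}
Let $\Omega=\Lambda_L$ with the normalized Lebesgue measure, and let $Ty=R\,\partial_yh|_\Omega$. By \eqref{lower gradient} and \eqref{upper gradient}, $T$ has the required properties with $C=4RK_Z$.

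Finally, suppose that $Z$ has cotype $q$. Then $\rL_2(\Omega,Z)$ has Gaussian cotype $q$, with a constant $c$ independent of $\Omega$. Hence
$$\Big(\sum_i\|x_i\|^q\Big)^{1/q}\leq\Big(\sum_i\|Tx_i\|^q\Big)^{1/q}\leq c\,(\E\|TG\|^2)^{1/2}\leq cC\,(\E\|G\|^2)^{1/2}.$$
So $E$ has Gaussian cotype $q$, which is equivalent to cotype $q$ by \cite{MP76}.
\end{proof}

Theorem \ref{letter Gaussian} now follows from Lemma \ref{embeddings separate}.

\section{The isometry groups of $\rL_p$-spaces}

In this section we follow the conventions of \cite{MS23}. The spaces $\rL_p$ are complex, and $\Isom(\rL_p)$ is the group of affine isometries with the topology of pointwise convergence. This is a Polish group. Recall that a subgroup of a Polish group which is Polish in the induced topology is closed.

\begin{proof}[Proof of Theorem \ref{letter isom}.$(\rm i)$]
If $p\leq q$, the embedding is constructed in \cite{MS23}. If $q<p\leq2$, the same result reduces the problem to the isometry group of a separable real Hilbert space $H$. By \cite[Proposition 4.8]{AIM21}, the nonsingular Gaussian functor identifies $\Isom(H)$ with a closed subgroup of the group $\Aut(\Omega,[\mu])$ of nonsingular automorphisms of a standard nonatomic probability space. This last group acts continuously on $\rL_q(\Omega,\mu)$ by the isometries
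$$\pi(\phi)u=\Big(\frac{\mathrm{d}\phi_*\mu}{\mathrm{d}\mu}\Big)^{1/q}u\circ\phi^{-1}.$$
The identity $\phi_*(|u|^q\mu)=|\pi(\phi)u|^q\mu$ shows that $\pi$ is a homeomorphism onto its image. This proves the sufficiency of the condition.

Conversely, suppose that $\Isom(\rL_p)$ embeds into $\Isom(\rL_q)$. Restricting to translations, we get a homomorphism $\Phi:\rL_p\to\Isom(\rL_q)$ which is a homeomorphism onto its image. So there are $v_1,\dots,v_n\in\rL_q$ and $\eta>0$ such that
$$\max_i\|\Phi(x)v_i-v_i\|\geq\eta\quad\text{whenever }\|x\|\geq1.$$
Define $f(x)=(\Phi(x)v_i)_{i\leq n}\in\ell_q^n(\rL_q)$. The distance between $f(x)$ and $f(y)$ depends only on $x-y$. Hence $f$ is uniformly continuous, and $\|f(x)-f(y)\|\geq\eta$ when $\|x-y\|=1$. If $q<2$, we compose $f$ with Schoenberg's embedding into a Hilbert space. In all cases, Lemma \ref{embeddings separate} shows that $\rL_p$ is $1$-separated by a $K$-convex space of cotype $\max(2,q)$, provided that $p\geq1$. By Proposition \ref{linearization}, $\rL_p$ has cotype $\max(2,q)$, which forces $p\leq\max(2,q)$. For $p<1$ there is nothing to prove.
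\end{proof}

\begin{proof}[Proof of Theorem \ref{letter isom}.$(\rm ii)$]
We work with $\rL_p(\R)$, which is isometric to $\rL_p$. Let $v=1_{[0,1]}$. Let $\Gamma$ be generated by the translation by $v$ and by the two linear isometries
$$(gu)(t)=2^{1/p}u(2t),\qquad(hu)(t)=2^{1/p}u(2t-1).$$
The functions $gv$ and $hv$ have disjoint supports, and $gv+hv=2^{1/p}v$.

Suppose that $\sigma$ is an affine isometric action of $\Gamma$ on a space $\rL_p(\Omega,\nu)$, with $\|\sigma_\gamma(0)\|=\|\gamma(0)\|$ for all $\gamma\in\Gamma$. Suppose also that its linear part $\pi$ comes from a measure preserving action, possibly twisted by a cocycle of modulus $1$. Then $|\pi(\gamma)u|$ and $|u|$ have the same distribution for all $\gamma$ and $u$.

The formula $J(\gamma(0))=\sigma_\gamma(0)$ defines an equivariant isometry $J$ on the orbit $\Gamma\cdot0$. This orbit contains the additive group $A$ generated by $v$, $gv$ and $hv$. The space $\rL_p(\Omega,\nu)$ is strictly convex, so $J$ preserves any relation $c=(1-t)a+tb$ with $a,b,c\in A$ and $0\leq t\leq1$. Taking midpoints shows that $J$ is additive on $A$. Since $v$ lies between $0$ and $2^{1/p}v\in A$, we also have $J(2^{1/p}v)=2^{1/p}Jv$.

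Put $w=Jv$. As $g$ and $h$ fix $0$, we have $J(gv)=\pi(g)w$ and $J(hv)=\pi(h)w$. Therefore
$$\|w\|=1,\qquad\pi(g)w+\pi(h)w=2^{1/p}w,\qquad\|\pi(g)w\pm\pi(h)w\|^p=2.$$
By the equality case of Clarkson's inequality for $p\neq2$ \cite{La58}, the functions $\pi(g)w$ and $\pi(h)w$ have disjoint supports. Comparing distributions, we find
$$\nu(|w|>2^{-1/p}t)=2\,\nu(|w|>t)\quad\text{for all }t>0.$$
So the function $t\mapsto t^p\,\nu(|w|>t)$ is invariant under $t\mapsto2^{1/p}t$. It tends to $0$ at infinity because $w\in\rL_p(\Omega,\nu)$. Hence it vanishes identically, which contradicts $\|w\|=1$.
\end{proof}

\end{document}
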